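# Weakly once-reinforced random walk is transient and diffusive in dimensions four and five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that once-reinforced random walk on $\mathbb Z^d$ with weak reinforcement is transient and converges to Brownian motion for every $d\ge4$. This establishes the weak-reinforcement half of Sidoravicius' conjecture in dimensions four and five. It was previously known for $d\ge6$.

## 1. Introduction

Fix $a>0$. Once-reinforced random walk $X$ on $\mathbb Z^d$, introduced by Davis [Da], starts at $0$ and crosses an incident edge with probability proportional to its weight. The weight is $a$ if the edge has been crossed before and $1$ otherwise. Sidoravicius conjectured that for $d\ge3$ the walk is transient for weak reinforcement and recurrent for strong reinforcement; see [Ko, §2] and [EK, §1.1].

**Previous results.** Elboim and Kozma [EK] proved transience and an invariance principle for $d\ge6$ and small $a-1>0$. Their argument passes from capacity to volume and needs $2d/(d-2)<d-2$. For $2\le d\le5$, no $a>1$ was known to give either recurrence or transience [BP, §1]. There were lower bounds on the range, of order $n^{d/(d+2)}$ by Collevecchio and Tarrès [CT] and $n^{d/(d+1)}$ by Bou-Rabee and Peres [BP].

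**Theorem.** *For each $d\ge4$ there is $\varepsilon_d>0$ such that the following hold when $|a-1|<\varepsilon_d$.*

1. *$X$ is almost surely transient. More precisely, for every $\kappa>1/(d-2)$, almost surely $|X_n|\ge\sqrt n\,(\log n)^{-\kappa}$ for all large $n$.*
2. *For some $\sigma=\sigma(a,d)>0$, the process $(X_{\lfloor nt\rfloor}/\sqrt n)_{t\ge0}$ converges in law, locally uniformly, to $\sigma\mathsf B$, where $\mathsf B$ is standard Brownian motion.*

The cases $d=4,5$ are new. We do not treat $d=3$ or strong reinforcement.

**Method.** Part of the proof resembles an idea of Dembo, Huang and Sidoravicius [DHS, Lemma 1.3]. One cuts an interacting walk at the times when it feels the interaction. Between these times it copies a reference walk, so the interactions can be counted using conditional hitting probabilities of frozen sets. Here the reference walk is the reinforced walk itself, restarted with no memory, and the frozen set is the past (Proposition 8).

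Induction on scales by concatenation comes from Elboim and Sly [ES] and from [EK]. From [EK] we also take the adversary that makes distant regions effectively independent (Lemma 3) and the exhaustion of edges (Lemma 4).

Two new arguments replace the capacity estimate of [EK].

- The smoothed occupation measure is almost harmonic wherever it is small. Its truncation is therefore almost superharmonic, whatever the walk does in crowded places. This rules out crowded places (Lemma 2 and Proposition 10).
- In dimension four the walk cannot be expected to avoid its past. We count encounters with the old past by a first moment, and show that each triggers only a short chain of encounters with the recent past (Proposition 8).

Throughout, $d\ge4$. A *site* is a point of $\mathbb Z^d$, and $B(x,r)$ is a closed Euclidean ball. Constants $C$ depend only on $d$ unless indicated.

## 2. Two lemmas of potential theory

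**Lemma 1.** *Let $\varepsilon\to0$ and $N\le\varepsilon^{-\gamma}$, where $\gamma=10^{-5}$. With probability tending to $1$, the following holds for every integer $1\le i\le N$. Given $\mathsf B$, an independent Brownian motion started at $\mathsf B_i$ ever comes within $\varepsilon$ of $\mathsf B[0,i-1]$ with probability at most $1/4$.*

*Proof.* By projection we may take $d=4$. Put $l=\log(1/\varepsilon)$ and $f(x)=(\varepsilon^2+|x|^2)^{-1}$. Since $f$ is positive and superharmonic, so is
$$U_i(x)=\int_0^{i-1/2}f(x-\mathsf B_s)\,ds.$$
By optional stopping, it suffices to show that for all $i$ we have $U_i\ge l/1800$ within $\varepsilon$ of $\mathsf B[0,i-1]$, and $U_i(\mathsf B_i)\le l/7200$.

Let $J=\int_0^{1/2}f(\mathsf B_s)ds$. The exit time $\tau$ of $B(0,\sqrt\varepsilon)$ exceeds $1/2$ with probability at most $Ce^{-1/(C\varepsilon)}$. On $\{\tau\le1/2\}$, Itô's formula for $\log(\varepsilon^2+|\mathsf B|^2)$ gives $l\le\mathcal M_\tau+4J$, where $\mathcal M$ is a martingale with $\langle\mathcal M\rangle_\tau\le4J$. The exponential martingale inequality gives $\mathbb P(J\le l/200)\le C\varepsilon^6$.

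Apply this at all times in $\varepsilon^3\mathbb Z\cap[0,N]$. With probability tending to $1$, $\mathsf B$ moves at most $\varepsilon$ between consecutive such times. Also $f(x-z)\ge f(x'-z)/9$ when $|x-x'|\le2\varepsilon$. This proves the lower bound.

Next, $U_i(\mathsf B_i)$ is stochastically dominated by $I=\int_{1/2}^N|\mathsf B_s|^{-2}ds$. In $\mathbb R^4$, the process $|\mathsf B_t|^{-1}\exp(\frac12\int_{1/2}^t|\mathsf B_s|^{-2}ds)$ is a positive local martingale. By Cauchy–Schwarz, $\mathbb Ee^{I/4}\le(C\,\mathbb E|\mathsf B_N|)^{1/2}\le CN^{1/4}$. So the upper bound fails for some $i$ with probability at most $CN^{5/4}\varepsilon^{1/28800}\to0$. ∎

Fix smooth radial functions $\varphi$ and $\chi_q$, $q=1,2,\dots$, with
$$\mathbf 1_{B(0,1/2)}\le\varphi\le\mathbf 1_{B(0,1)},\qquad \mathbf 1_{B(0,q)}\le\chi_q\le\mathbf 1_{B(0,q+1)}.$$
Write $S(x,q)=\{x':q\le|x'-x|\le q+1\}$.

**Lemma 2.** *For $k,H\ge1$ there is an integer $R(k,H)\ge H$ with the following property. Let $A\ge1$, $K\ge K_0(k,H,A)$ and $0<\varepsilon\le\varepsilon_0(k,H,A,K)$. Let $\nu$ be a finite measure on $\mathbb R^d$, let $u=\varphi*\nu$, and let $Z$ be a nonempty set of at most $k$ points. Put*
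$$O=\{x\in B(0,24AK):u(x)\le1,\ \operatorname{dist}(x,Z)\ge H\}.$$
*Assume that*

1. *$\nu(B(0,K/4))\le2K^2$;*
2. *$|\Delta u|\le\varepsilon$ on $O$;*
3. *$|\int u\,\Delta\chi_q(\cdot-x)|\le\varepsilon$ whenever $S(x,q)\subset O$.*

*Then $u(x)\le1$ for all $x\in B(0,3AK)$ with $\operatorname{dist}(x,Z)\ge R(k,H)$.*

It matters that $R$ does not depend on $A$ or $K$.

*Proof.* In this proof $C$ may depend on $k$ and $H$. Put $T=3AK$ and
$$p(x)=\sum_{z\in Z}\Big(\frac{2H}{|x-z|}\Big)^{d-2},\qquad v=\min(u+p,1)+\varepsilon(64T^2-|x|^2).$$
Let $F=\{u+p\ge1\}$. In the open ball of radius $8T$, every point with $u+p\le1$ is interior to $O$. Hence $v$ is nonnegative, continuous and superharmonic in that ball. Let $\omega=-\Delta v$ be its Riesz measure. Averaging and using assumption 1 gives, for small $\varepsilon$,
$$\inf_{B(0,K/8)}v\le CK^{2-d}.\tag{1}$$

There is $c_0=c_0(k)>0$ such that for every $x\in F\cap B(0,7T)$, we have $v\ge c_0$ on a ball of radius $1/4$ inside $B(x,2)$. Indeed, if $p(x)\ge1/2$, use $B(x,1/4)$. Otherwise $\nu(B(x,1))\ge1/2$, so some ball of radius $1/4$ centred in $B(x,1)$ has $\nu$-mass bounded below, and $u$ is bounded below on it. Thus a volume bound on $\{v\ge c_0\}$ bounds the number of balls of radius $4$ needed to cover $F$.

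*Step 1: a shell that avoids $F$.* Let $E=\{v\ge c_0\}\cap B(0,7T)$, and let $G$ be the Green operator of $B(0,8T)$. We have $G\mathbf 1_E\le C|E|^{2/d}$ everywhere and $G\mathbf 1_E\ge T^{2-d}|E|/C$ on $B(0,7T)$. The minimum principle gives $v\ge T^{2-d}|E|^{1-2/d}/C$ on $B(0,7T)$. By (1), $|E|$ is bounded independently of $K$. For large $K$, some $S(0,q)$ with $5T\le q\le6T$ therefore avoids $F$.

*Step 2: a bound independent of $A$.* If $S(x,q)\subset B(0,7T)$ avoids $F$, it lies in $O$. Testing $\omega$ against $\chi_q(\cdot-x)$ and using assumption 3 gives
$$\omega(B(x,q))\le C\,|Z\cap B(x,q)|+C\varepsilon T^d.\tag{2}$$
So $\omega(B(0,5T))\le C$ for small $\varepsilon$. In the Riesz decomposition of $v$ on $B(0,5T)$, the harmonic part is at most $CK^{2-d}$ on $B(0,4T)$, by (1) and Harnack's inequality. For large $K$,
$$v(x)\le\frac{c_0}4+C\int_{B(0,5T)}|x-x'|^{2-d}\,\omega(dx'),\qquad x\in B(0,4T).\tag{3}$$
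Integrating over $E'=\{v\ge c_0\}\cap B(0,4T)$ gives $|E'|\le C|E'|^{2/d}$. Hence $F\cap B(0,3T)$ is covered by $N=N(k,H)$ balls of radius $4$.

*Step 3: localisation.* Take a large integer $q_0=q_0(k,H)\ge H$ and put $R=q_0+11N+2$. We may assume $T\ge R$. Suppose that $x\in F\cap B(0,T)$ and $\operatorname{dist}(x,Z)\ge R$. Some $S(x,q)$ with $q_0\le q\le q_0+11N$ avoids $F$, so $\omega(B(x,q))\le C\varepsilon T^d$ by (2). Averaging (3) over the ball of radius $1/4$ associated with $x$ gives
$$c_0\le c_0/4+C(q_0-2)^{2-d}+C\varepsilon T^d.$$
This is false for large $q_0$ and small $\varepsilon$. ∎

## 3. The induction hypotheses

### A common noise

Put $\delta=1-\min(a,1/a)$ and assume $\delta\le1/2$. Let $\Phi_0,\Phi_1,\dots$ be i.i.d. random maps from sets $S$ of lattice directions to lattice directions. We require that $\Phi_n(S)$ has the law of a step when the previously crossed incident edges are those in $S$.

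Each direction has probability at least $(1-\delta)/2d$. We may therefore let $\Phi_n$ be a uniformly chosen constant map with probability $1-\delta$. Otherwise we call it *marked* and draw its values independently from the residual laws. The law of $\Phi_n$ is invariant under signed permutations of the coordinates. We allow any filtration in which $\Phi_n$ is $\mathcal F_{n+1}$-measurable and independent of $\mathcal F_n$.

For a ball $\Omega$, a *walk in $\Omega$* is an adapted process $W$ on $\mathbb Z^d$ with the following properties.

- If $W_n\in\Omega$, then $W_{n+1}=W_n+\Phi_n(S_n)$. Here $S_n$ lists the edges at $W_n$ already crossed by $W$.
- If $W_n\notin\Omega$, then $W_{n+1}$ is arbitrary, except that $\Omega$ can only be entered by a unit step.

A walk in $\Omega$ is also a walk in every ball contained in $\Omega$. A walk may start at a stopping time, and its history then begins at that time.

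The *fresh walk* $X^b=(X^b_n)_{n\ge b}$ starts from $0$ at time $b$ and follows the first rule everywhere. Thus $X=X^0$. Define the number of disagreements and the occupation measure by
$$D(W,W';b,c)=\#\{b\le n<c:W_{n+1}-W_n\ne W'_{n+1}-W'_n\},\qquad\mu_n=\sum_{j<n}\delta_{W_j}.$$

### Constants and hypotheses

Set
$$\beta=10^{-8},\quad\theta=\frac{\beta}{4d+9},\quad M=\frac{8d+24}{\theta},\quad k=\lceil4/\theta\rceil,\quad R=R(k,6),\quad A=10kR.$$
Fix an integer $K$ larger than $2k$, $R(k,80A)$, $K_0(k,6,A)$ and $K_0(k,80A,A)$. Lemma 6 imposes one more lower bound on $K$, depending only on $d$ and $A$. All these constants depend only on $d$.

A *scale* is a number $K^j$ with $j\ge1$. Put $m(r)=(\log r)^6$. A site $y$ is *$r$-light* at time $n$ if
$$\mu_n(B(y,r/4))\le m(r)r^2.$$
It is an *$r$-anchor* if in addition $B(y,30Ar)\subset\Omega$.

We say that $(y,r)$ *fails* if, at some time $n$ when $y$ is an $r$-anchor, one of the following is false.

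- **(i)** Every site of $B(y,2Ar)$ is within $Ar/(2K)$ of an $(r/K)$-light site.
- **(ii)** $\mu_n(B(y,Ar))\le r^2(\log r)^7$.
- **(iii)** $D(W,X^b;b,c)\le r^\beta$ whenever $b\le c\le n$, $c-b\le r^2$ and $W[b,c]\subset B(y,Ar)$.

The hypotheses at scale $r$ are:

- **(P$_r$)** For every site $y$ and every walk in $B(y,30Ar)$, the pair $(y,r)$ fails with probability at most $r^{-M}$.
- **(F$_r$)** With probability at least $1-r^{-M}$, we have $D(X^0,X^b;b,r^2)\le r^\beta$ for all $0\le b\le r^2$.

### Preliminary lemmas

**Lemma 3.** *Suppose the balls $\Omega_i=B(y_i,30Ar_i)\subset\Omega$ are at mutual distance more than $2$, and each (P$_{r_i}$) holds. For any walk in $\Omega$, the probability that all the $(y_i,r_i)$ fail is at most $\prod r_i^{-M}$.*

*Proof.* The local history in $\Omega_i$ records the initial site if it lies in $\Omega_i$, the entrance edges, and the maps $\Phi_n$ used in $\Omega_i$, in order. It determines whether $(y_i,r_i)$ has failed.

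Let $V_i$ be the supremum of the probability of eventual failure given the current local history. The supremum is over all rules that choose each later entrance edge, or no further entrance, from the local history. Every such rule is realised by a walk in $\Omega_i$, so initially $V_i\le r_i^{-M}$.

An entrance cannot increase $V_i$. A step from a site of $\Omega_i$ does not increase $V_i$ in conditional mean, and leaves the other $V_j$ unchanged. Thus $\prod V_i$ is a nonnegative supermartingale. It equals $1$ once all the failures have occurred. ∎

**Lemma 4.** *Let $B(z,q)\subset\Omega$ with $q\ge1$. From any stopping time, the conditional mean time to leave $B(z,q)$ is at most $Cq^{2d+1}$.*

*Proof.* Until it crosses a new edge, the walk is a random walk on a fixed network with conductances in $[1/2,2]$. By the commute time identity, the mean exit time of that walk is at most $Cq^{d+1}$. There are at most $Cq^d$ new edges to cross. ∎

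**Lemma 5.** *There are $\delta_1>0$ and $t_*$, depending only on $d$, with the following property. Suppose $\delta\le\delta_1$ and (F$_r$) holds for all scales $r\le r_1$, where $r_1$ is a scale. Then for integers $1\le t\le r_1^2$,*
$$\mathbb E|X_t|^2\ge t/2,\qquad\mathbb E|X_t|^{20}\le Ct^{10}.$$
*If also $t\ge t_*$, there are $\sigma_t\in[1/C,C]$ and a coupling such that*
$$\mathbb P\Big(\sup_{x\le t}|X_{\lfloor x\rfloor}-\sigma_t\mathsf B_x|>t^{0.47}\Big)\le t^{-0.04}.\tag{4}$$
*If (F$_r$) holds at all scales, then $\sigma_t$ converges.*

*Proof.* For $I=[b,c)$ put $Y(I)=X^b_c$. Let $\mathcal I_j$ be the partition of $[0,t)$ induced by the dyadic intervals of length $2^j$. For $I\in\mathcal I_j$, consider $Y(I)$ minus the sum of $Y$ over its children.

For fixed $j$ these errors are independent and symmetric. Their $L^{20}$ norms are at most $C2^{j\beta}$, by (F$_r$) at the least scale with $r^2\ge|I|$. The norms are also at most $C4^j\delta^{1/20}$, because the error vanishes unless a map in $I$ is marked. The Khintchine and Minkowski inequalities give
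$$\Big\|X_t-\sum_{I\in\mathcal I_i}Y(I)\Big\|_{20}\le C\sqrt t\sum_{j>i}2^{-j/2}\min(2^{j\beta},4^j\delta^{1/20}).$$
For $i=0$ the sum on the left is a simple random walk, and the series on the right tends to $0$ with $\delta$. This proves the moment bounds. If (F$_r$) holds at all scales, let $t\to\infty$ and then $i\to\infty$ to see that $\mathbb E|X_t|^2/t$ converges.

Put $q=\lceil t^{3/4}\rceil$, $\sigma_t^2=\mathbb E|X_q|^2/(dq)$ and $\xi_j=X^{jq}_{(j+1)q}$. By (F$_r$) and the moment bound, with probability $1-O(t^{-1/2})$,
$$\max_{n\le t}\Big|X_n-\sum_{j<\lfloor n/q\rfloor}\xi_j\Big|\le Ct^{1/4+\beta}+t^{0.45}.$$

Given their absolute values, the coordinates of $\xi_j$ have independent uniform signs. Sample the absolute values independently of a Brownian motion. Then embed each coordinate of the partial sums in the corresponding Brownian coordinate, using exit times of symmetric intervals.

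In each coordinate the time increments are i.i.d., with mean $\sigma_t^2q$ and variance at most $Cq^2$. By Kolmogorov's inequality, with probability $1-O(t^{-0.05})$ all embedding times are within $t^{0.9}$ of their means. Brownian increments over subintervals of $[0,Ct]$ of length $Ct^{0.9}$ are at most $t^{0.46}$, except with superpolynomially small probability. Brownian scaling now gives (4). ∎

**Lemma 6 (base case).** *There is $r_0$ with the following property. For every $L_0$ and all sufficiently small $\delta$, (F$_r$) holds for scales $r\le L_0$, and (P$_r$) holds for scales $r_0\le r\le L_0$.*

*Proof.* For (F$_r$), note that there are no disagreements if none of the first $r^2$ maps is marked.

For (P$_r$), first take $a=1$, so that (iii) is trivial. Consider the successive *passages*, each running from a visit to $B(y,3Ar)$ to the next exit from $\Omega=B(y,30Ar)$. Their durations divided by $r^2$ have uniformly exponential conditional tails.

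Every passage after the first starts at distance at least $3Ar-1$ from $y$. By the standard Green function bounds, its conditional mean time in $B(y,r/4)$ is at least $r^2/C_1$. Its conditional mean time in $B(x,r/(4K))$, for $x\in B(y,2Ar)$, is at most $C_1K^{-d}r^2$. Here $C_1$ depends only on $d$ and $A$.

Put $N=\lceil3C_1m(r)\rceil$. By Bernstein's inequality for martingales, the following hold with probability at least $1-Cr^de^{-m(r)/C}$.

- The site $y$ is no longer light once $N$ passages are complete.
- The first $N$ passages last at most $Cm(r)r^2$ in total.
- They spend at most $2C_1K^{-d}r^2N$ in each of the balls $B(x,r/(4K))$.

If $K^{d-2}\ge16C_1^2$ and $r$ is large, the last bound makes every site of $B(y,2Ar)$ $(r/K)$-light. So the failure probability is at most $r^{-M}/3$ for $r\ge r_0$.

Now let $a\in[1/2,2]$ and $r_0\le r\le L_0$. By uniform ellipticity there is $T=T(L_0)$ such that $y$ remains light after $T$ steps in $\Omega$ with probability at most $r^{-M}/3$. Until it first uses a marked map in $\Omega$, the walk coincides with a walk in $\Omega$ for $a=1$, and (iii) holds. The failure probability is thus at most $2r^{-M}/3+T\delta$. ∎

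## 4. The induction step

Let $\delta\le\delta_1$ and let $L$ be a scale. Assume (F$_r$) for all scales $r<L$, and (P$_r$) for $r_0\le r<L$. We prove (F$_L$) and (P$_L$) when $L$ exceeds a constant $L_0$ depending only on $d$.

Put $\lambda=\log L$, and let $\ell$ be the largest scale not exceeding $L^\theta$. "With overwhelming probability" (w.o.p.) means with probability at least $1-e^{-\lambda^2/C}$, uniformly over the walks considered. An intersection of $L^C$ such events again holds w.o.p.

All domains have radius at most $L^4$, and fresh walks are regarded as walks in $B(0,L^4)$. There are at most $L^{4d+1}$ pairs $(y,r)$ with $y\in\Omega$ and $r\le L$. By the choice of $M$,
$$L^{4d+1}\ell^{-M}\le L^{-\theta M/2}\le L^{-10}.\tag{5}$$

### 4.1. Calm sites and intervals

For $\varrho\ge\ell$, a site $x\in\Omega$ is *$\varrho$-calm* at time $n$ if both of the following hold.

- $\mu_n(B(x,\varrho'))\le\lambda^8\varrho'^2$ for all $\varrho'\in[\ell,\varrho]$.
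- $D(W,X^b;b,c)\le\ell^{2\beta}$ whenever $c\le n$, $W_c=x$ and $0\le c-b\le\ell^2$.

A site that is calm at time $n$ is calm at all earlier times.

Put $\Lambda=\lfloor\ell^\beta\rfloor$. A *level* is an integer $t=\ell^2\Lambda^i\le L^2/\lambda^{40}$ with $i\ge0$. There are at most $C$ levels. Put $\rho(t)=\lambda^4\sqrt t$.

A time interval is *$t$-calm* for $W$ if its length is at most $t$ and, at each of its times $n$, every site of $B(W_n,\rho(t))$ is $\rho(t)$-calm. For a level $s\le t$, its subintervals of length at most $s$ are $s$-calm. We call $X^c$ *$t$-regular* if $[c,c+t]$ is $t$-calm for $X^c$. This event depends only on $\Phi_c,\dots,\Phi_{c+t-1}$, and is invariant under signed permutations.

**Lemma 7.** *(a) Let $y$ be an $r$-anchor at time $n$, where $r\in[\ell^2,L]$ is a scale. Suppose no $(y',r')$ with $y'\in B(y,Ar)$ and $\ell\le r'\le r$ fails. Then every site of $B(y,Ar/2)$ is $r$-calm at time $n$.*

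*(b) For every level $t$, a fresh walk is $t$-regular with probability at least $1-L^{-10}$.*

*Proof.* Iterating (i), each site $x\in B(y,Ar/2)$ is within $Ar'/2$ of an $r'$-anchor, for every scale $r'\in[\ell,r]$. Then (ii) gives the first condition of calmness, since $K^2\lambda^7\le\lambda^8$. Property (iii) at scale $\ell^2$ gives the second, since a path of at most $\ell^2$ steps ending at $x$ stays in $B(x,\ell^2)$.

For (b), every site of $B(0,L^3)$ is an $(L/K)$-anchor during the first $t$ steps. By (5), with probability at least $1-L^{-10}$ no pair with scale in $[\ell,L/K]$ fails. Apply (a). ∎

### 4.2. Calm walks rarely disagree

**Proposition 8.** *Let $W,W'$ be two walks, possibly equal, driven by the same noise. W.o.p., for every level $t$ and every interval $[b,n]$ that is $t$-calm for both,*
$$D(W,W';b,n)\le\ell^{3\beta},\qquad|W_n-W_b|\le\lambda^3\sqrt t.$$

Applying the displacement bound with $W'=W$ one step at a time gives the following consequence.

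> $(*)$ Suppose $j\le n$ and all sites of $B(W_j,2\rho(t))$ are $\rho(t)$-calm at time $n$. Then $[j,(j+t)\wedge n]$ is $t$-calm, and $W$ stays within $\lambda^3\sqrt t$ of $W_j$ during it.

*Proof.* We induct on the level. At $t=\ell^2\Lambda^i$ we prove the disagreement bound $w_i=2\ell^{2\beta}\lambda^{(3d+22)i}$, which is at most $\ell^{3\beta}$. For $i=0$ this bound follows from the definition of calmness.

Each site is visited at most $\lambda^8\ell^2+1$ times while it is calm. So there are at most $L^C$ possible starting times $b$, and they can be enumerated by stopping times. Fix one of them.

For $i\ge1$ write $s=t/\Lambda$ and $w=w_{i-1}$. Let $e$ be the largest $n\in[b,b+t]$ with these two properties:

- $[b,n]$ is $t$-calm for both walks;
- if $i\ge1$, the level-$s$ conclusions hold on all intervals ending by time $n$, for all pairs chosen from $W$, $W'$ and the $X^c$ with $b\le c\le b+t$.

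Put $e=b-1$ if there is no such $n$. Then $\{n\le e\}\in\mathcal F_n$ for $n\ge b$. By induction the second property holds w.o.p. for all $n$, so it suffices to prove the conclusions on $[b,e]$.

Put $h=t^{0.47}$ and $\sigma=\sigma_t$. If $c\in[b,e]$ and $X^c$ is $t$-regular, then
$$|W_n-W_c-X^c_n|\le h\qquad(c\le n\le e),\tag{6}$$
and likewise for $W'$. For $i=0$ this follows from calmness. For $i\ge1$, splitting into intervals of length $s$ gives the bound $2\Lambda w\le h$.

*Displacement.* Let $c$ be a stopping time, and condition on $\mathcal F_c$ on the event $\{b\le c\le e\}$. By (4), (6) and Lemma 7(b), $W$ moves farther than $\lambda\sqrt t/2$ from $W_c$ by time $e$ with probability at most $1/2$. So w.o.p. there are fewer than $\lceil\lambda^2\rceil$ successive such moves. This proves the displacement bound.

*Disagreements, for $i\ge1$.* It suffices to show that, under the same conditioning,
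$$\mathbb P\big(D(W,W';c,e)>\lambda^{3d+19}w\mid\mathcal F_c\big)\le1/2.\tag{7}$$
Indeed, restart each time the count exceeds this threshold. W.o.p. there are fewer than $\lceil\lambda^2\rceil$ restarts, which gives the bound $w_i$.

Divide the time after $c$ into *blocks* of length $s$. Each stretch of $s$ steps in $[c,e)$ contains at most $w$ disagreements. Put $g=\lfloor s/(10w)\rfloor$, and call $c+g,c+2g,\dots$ *grid times*. Starting from $n_0=c-1$, define the following times for as long as they exist.

- $\tau_j$ is the first grid time $\tau\le e$ such that $\tau-g>n_{j-1}$ and $[\tau-g,\tau)$ contains no disagreement.
- $n_j$ is the first disagreement in $[\tau_j,e)$.

A stretch of $s$ steps contains more than $w$ full grid intervals. Hence every disagreement in $[c,e)$ lies in $[c,c+s)$ or in some $[n_j,n_j+s)$.

The walks take identical steps during $[\tau_j-g,n_j)$, and see different sets of crossed edges at time $n_j$. So at time $n_j$ one of them is at a site that it visited by time $\tau_j-g$. Call $n_j$ an *old hit* if one of the walks is then at a site that it visited by time $c$. Otherwise call it a *new hit*.

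Couple $X^c$ with $\sigma\mathsf B$ as in (4), independently of $\mathcal F_c$. With probability $1-o(1)$ the coupling succeeds and $X^c$ is $t$-regular. Call this event $\mathcal E$.

*Old hits.* Let $\mu'=\mu_c+s\delta_{W_c}$. By $(*)$ at level $s$, every site $x\in B(W_c,\rho(t)/2)$ visited by time $c$ satisfies
$$\mu'(B(x,\lambda^3\sqrt s))\ge s.$$
The added atom accounts for visits during the last $s$ steps.

With probability $1-o(1)$ we have $|\sigma\mathsf B_{js}|\le\lambda\sqrt{js}$ for all $1\le j\le\Lambda$. Suppose this and $\mathcal E$ hold. Then an old hit by $W$ in the block starting at $c+js$, $j\ge1$, forces
$$\mu'\big(B(W_c+\sigma\mathsf B_{js},\,3\lambda^3\sqrt s)\big)\ge s.$$
This ball lies in $B(W_c,4\lambda^3\sqrt{js})$, whose $\mu'$-mass is at most $C\lambda^{14}js$ by calmness. It contains any given point with probability at most $C\lambda^{3d}j^{-d/2}$. The expected number of such $j$ is therefore at most
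$$C\lambda^{3d+14}\sum_{j\le\Lambda}j^{1-d/2}\le C\lambda^{3d+15},$$
since $d\ge4$. The same applies to $W'$. So with probability $1-o(1)$, at most $Q=\lambda^{3d+16}$ blocks contain an old hit.

*New hits.* For a grid time $\tau\le e$, consider the $\mathcal F_\tau$-measurable set
$$\Gamma_\tau=(W[c,\tau-g]-W_\tau)\cup(W'[c,\tau-g]-W'_\tau).$$
Call it *thin* if an independent copy of $\sigma\mathsf B$ ever comes within $2h$ of it with probability at most $1/4$.

On $\mathcal E$, the set $\Gamma_\tau$ lies within $4h$ of $\sigma(\mathsf B[0,\tau-c-g]-\mathsf B_{\tau-c})$. Also
$$t/g\le20\Lambda w\le t^{3\beta},\qquad 6h/(\sigma\sqrt g)\le t^{-0.02}.$$
Rescale time by $g$ and apply Lemma 1 with $\varepsilon=t^{-0.02}$. With probability $1-o(1)$, all the sets $\Gamma_\tau$ are thin.

Call $j$ *bad* if $\Gamma_{\tau_j}$ is thin and $n_j$ is a new hit. Apply (4), (6) and Lemma 7(b) at time $\tau_j$, with the set $\Gamma_{\tau_j}$ frozen. They show that $j$ is bad with probability at most $1/4+o(1)\le1/2$ given $\mathcal F_{\tau_j}$. Whether $j$ is bad is known by time $\tau_{j+1}$. So the probability of $\lceil\lambda^2\rceil$ consecutive bad indices is at most $t2^{-\lambda^2}$. With probability $1-o(1)$, every run of consecutive new hits therefore has length at most $\lambda^2$.

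*Counting.* A run between two old hits in the same block stays in that block. There are at most $Q+1$ other runs. So the $n_j$ lie in at most $Q+(Q+1)\lambda^2$ blocks, and all disagreements lie in at most $\lambda^{3d+19}$ blocks. Each block contains at most $w$ of them. This proves (7). ∎

### 4.3. The occupation measure is almost harmonic in calm regions

**Lemma 9.** *Fix a nonzero smooth compactly supported $\Psi$ and a walk $W$. W.o.p., the following holds for all scales $r\in[\ell^2,L]$, all $y\in\mathbb R^d$ and all $n$. Put $\psi=\Psi((\cdot-y)/r)$ and $\Sigma=\operatorname{supp}\nabla\psi$. If every site within $2r$ of $\Sigma$ is $r$-calm at time $n$, then*
$$\Big|\int\Delta\psi\,d\mu_n\Big|\le C\lambda^5.$$
*The constants may depend on $\Psi$.*

*Proof.* The $r$-neighbourhood of $\Sigma$ has $\mu_n$-mass at most $C\lambda^8r^2$. Rounding $y$ to a site thus changes the integral by $O(\lambda^8/r)$. By a union bound we may fix $r$ and a site $y$, and assume calmness within $3r/2$ of $\Sigma$. Note that $\psi$ vanishes outside the convex hull of $\Sigma$, and hence outside $\Omega$.

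Let $t$ be the largest level not exceeding $r^2/\lambda^{40}$. Divide time into blocks of length $t$. Call a block *used* if it starts within $r/2$ of $\Sigma$.

By $(*)$, up to time $n$ an unused block stays at distance more than $1$ from $\Sigma$. It contributes neither to the change of $\psi(W)$ nor to the integral. A used block is $t$-calm and stays within $r$ of $\Sigma$. So the number of used blocks completed by time $n$ is at most
$$J=\lceil C\lambda^8r^2/t\rceil\le C\Lambda\lambda^{48}.$$

Let $c_j$ be the start of the $j$th used block. Put $Y_j=X^{c_j}_{c_j+t}$ if $X^{c_j}$ is $t$-regular and this vector has length at most $2\lambda^3\sqrt t$. Otherwise put $Y_j=0$. By symmetry, given $\mathcal F_{c_j}$ the vector $Y_j$ has mean zero and covariance $\alpha I$ for a deterministic $\alpha$. Lemmas 5 and 7(b) give $t/C\le\alpha\le Ct$.

With derivatives evaluated at $W_{c_j}$, the variables
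$$\zeta_j=\nabla\psi\cdot Y_j+\tfrac12Y_j\cdot\nabla^2\psi\,Y_j-\tfrac\alpha2\Delta\psi$$
are martingale differences. They are bounded by $1$, and their conditional variances are at most $Ct/r^2$. For total conditional variance at most $V$, Freedman's inequality [Fr] bounds the probability that some partial sum exceeds $x$ in modulus by $2e^{-x^2/(2V+2x)}$. Here $V\le C\lambda^8$, so w.o.p. the first $J$ partial sums are at most $\lambda^5$ in modulus.

By Lemma 7(b), w.o.p. at most $\lambda^2$ of these $J$ fresh walks are not regular. For every other completed used block, Proposition 8 and Taylor's formula give
$$\psi(W_{c_j+t})-\psi(W_{c_j})=\zeta_j+\frac{\alpha}{2t}\sum_{i=c_j}^{c_j+t-1}\Delta\psi(W_i)+O\Big(\frac{\ell^{3\beta}}r+\frac{\lambda^9t^{3/2}}{r^3}\Big).$$
The errors sum to $O(\lambda^{48}\ell^{4\beta-2}+\lambda^{-3})=o(1)$. Each exceptional block, and the final incomplete block, contributes $O(1)$ to each term. Summing over blocks proves the lemma, because $\psi$ is bounded. ∎

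### 4.4. Calmness spreads from one light site

Let $\mathcal G_n$ be the union of the balls $B(y,AL)$ over all $L$-anchors $y$ at time $n$.

**Proposition 10.** *For any walk, with probability at least $1-2L^{-2M}$, the following hold for all $n$.*

1. *Properties (i) and (ii) hold at scale $L$ for every $L$-anchor.*
2. *Suppose $b\le c\le n$, $c-b\le L^2$ and $W[b,c]\subset\mathcal G_n$. Then $[b,c]$ can be divided into at most $\ell^{4d+8}$ intervals, each of which has length one or is $t$-calm for some level $t$.*

*Proof.* Consider the failures at scales in $[\ell,\ell^2]$. By Lemma 3 and (5), the probability that $k$ of them have centres mutually more than $70A\ell^2$ apart is at most $L^{-k\theta M/2}\le L^{-2M}$. Outside this event, all their centres lie within $70A\ell^2$ of a nonempty set $Z$ of at most $k$ sites. Let $Z^*$ be the $K\ell^2$-neighbourhood of $Z$.

We also assume the following events, which hold w.o.p.

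- Statement $(*)$ holds at all levels.
- Lemma 9 holds for $\varphi$ and for $\varphi*\chi_q$, $q\le24AK$.
- For every site $z$ and integer $1\le q\le\ell^3$ with $B(z,q)\subset\Omega$, each of the first $L$ sojourns in $B(z,q)$ lasts at most $C\lambda^2q^{2d+1}$. This follows by iterating Lemma 4.

The rest of the proof is deterministic. Fix $n$ and write $\mu=\mu_n$.

**Claim.** *For every scale $r\in[K\ell^2,L]$ and every $r$-anchor $y$:*

- *(a) $\mu(B(y,Ar)\setminus Z^*)\le\lambda^7r^2/2$.*
- *(b) A site $x\in B(y,Ar/2)$ is $\varrho$-calm whenever $\ell\le\varrho\le r$ and $B(x,\varrho)\cap Z^*=\emptyset$.*
- *(c) If $r\ge K^2\ell^2$, every site of $B(y,2Ar)$ is within $Ar/(2K)$ of an $(r/K)$-anchor.*

We prove the claim at scale $Kr$, successively for $r=\ell^2,K\ell^2,\dots,L/K$. Let $y$ be a $Kr$-anchor. Put $H=80A$ if $r=\ell^2$, and $H=6$ otherwise. We apply Lemma 2 to the images of $\mu/(m(r)r^2)$ and $Z$ under $x\mapsto(x-y)/r$. Its first assumption holds because $m(Kr)\le2m(r)$.

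If $\xi\in O$, then $u(\xi)\le1$, so a site nearest to $y+r\xi$ is an $r$-anchor. All sites within $3r$ of $y+r\xi$ are then $r$-calm. This follows from Lemma 7(a) if $r=\ell^2$, and from (b) at scale $r$ otherwise. Lemma 9 now gives the other two assumptions of Lemma 2, with $\varepsilon=C\lambda^5/m(r)\le C/\lambda$. We conclude:
$$\text{every site of }B(y,3AKr)\text{ at distance at least }R(k,H)r\text{ from }Z\text{ is an }r\text{-anchor.}\tag{8}$$
Covering these sites by balls of radius $r/4$ centred among them shows that their total mass is at most $C\lambda^6r^2$.

Suppose $r=\ell^2$. Since $K\ge R(k,80A)$, statement (8) applies to all sites of $B(y,3AKr)\setminus Z^*$. This gives (a). These sites are also $r$-calm, by Lemma 7(a).

Suppose $r>\ell^2$. Every site is within $3kRr\le Ar/2$ of a site at distance at least $Rr$ from $Z$. So (8) gives (c). Each ball $B(z,Rr)$, $z\in Z$, that contains a site of $B(y,AKr)$ then lies in $B(y',Ar)$ for an $r$-anchor $y'$. By (a) at scale $r$,
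$$\mu(B(y,AKr)\setminus Z^*)\le C\lambda^6r^2+k\lambda^7r^2/2\le\lambda^7K^2r^2/2.$$
This is (a). Also, (c) and the claim at scale $r$ give (b) for $\varrho\le r$.

In both cases, (a) supplies the mass bound in (b) for radii between $r$ and $Kr$. The claim is proved.

Iterate (c). If $y$ is an $L$-anchor, every site $x\in B(y,2AL)$ is within $Ar/2$ of an $r$-anchor, for each scale $r\in[K\ell^2,L/K]$. For these $x$ and $r$,
$$\mu(B(x,r)\setminus Z^*)\le\lambda^7r^2.\tag{9}$$
Moreover, $x$ is $\varrho$-calm whenever $\ell\le\varrho\le L/K$ and $B(x,\varrho)$ avoids $Z^*$.

*Time near $Z$.* Let $z\in Z$ be within $10K\ell^2$ of $\mathcal G_n$. Choose an integer $q\in[10K\ell^2,20kK\ell^2]$ such that $S(z,q)$ avoids $Z^*$. By (9), this shell has mass at most $C\lambda^7\ell^4$. Every sojourn in $B(z,q)$ after the first is immediately preceded by a visit to the shell. The total time spent in these balls is therefore at most
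$$C\lambda^7\ell^4\cdot\lambda^2\ell^{4d+2}\le\ell^{4d+7}.\tag{10}$$
Together with (a) and (c) at scale $L$, this proves part 1.

*Dividing the interval.* Proceed greedily from $b$. At time $j$, put $\varrho=\min(\operatorname{dist}(W_j,Z),L/K)$. If $\varrho\le10K\ell^2$, take a single step. By (10) this happens at most $\ell^{4d+7}$ times.

Otherwise let $t$ be the largest level not exceeding $\varrho^2/\lambda^{40}$, and take $[j,(j+t)\wedge c]$. By the sentence after (9) and by $(*)$, this interval is $t$-calm, and $W$ moves at most $\varrho/4$ during it. Unless it is the last interval, its length is at least $\varrho^2/(\Lambda\lambda^{40})$.

There are at most $C\Lambda\lambda^{40}$ intervals with $\varrho=L/K$, since $c-b\le L^2$. The remaining intervals with $\varrho\in[2^i,2^{i+1})$ are spent in $\mathcal G_n\setminus Z^*$, within $2^{i+2}$ of $Z$. By (9), that set has mass at most $C\lambda^74^i$. So there are at most $C\Lambda\lambda^{47}$ of them for each $i$. The total is at most $\ell^{4d+7}+C\Lambda\lambda^{48}\le\ell^{4d+8}$. ∎

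### 4.5. Closing the induction

Let $W$ be a walk in $B(y,30AL)$. Apply Proposition 10 to $W$. For each of the first $L^3$ times $b$ at which $W_b\in B(y,AL)$, apply Proposition 10 to $X^b$ and Proposition 8 to the pair $(W,X^b)$. All these conclusions hold with probability at least $1-CL^{3-2M}\ge1-L^{-M}$.

Suppose they hold, and let $y$ be $L$-light at time $n$. Then (i) and (ii) hold. Let $[b,c]$ be as in (iii). By (ii), $b$ is among the first $L^3$ visits to $B(y,AL)$. During the first $L^2$ steps of $X^b$, every site of $B(0,L^2)$ is an $L$-anchor for $X^b$. So part 2 of Proposition 10 applies to both walks on $[b,c]$.

The common refinement of the two divisions has at most $2\ell^{4d+8}$ intervals. Each has length one or is calm for both walks at a common level. By Proposition 8,
$$D(W,X^b;b,c)\le2\ell^{4d+8+3\beta}\le\ell^{4d+9}\le L^\beta.$$
This proves (P$_L$). The same argument for the pairs $(X^0,X^b)$ on $[b,L^2]$, $0\le b\le L^2$, proves (F$_L$).

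## 5. Proof of the theorem

Take $L_0$ from Section 4, large enough that $\ell\ge r_0$ whenever $L>L_0$. Then take $\delta\le\delta_1$ small enough for Lemma 6. By induction, (F$_r$) holds at every scale. By Lemma 5, (4) holds for all large $t$, and $\sigma_t\to\sigma>0$. This proves the invariance principle.

Let $\kappa>1/(d-2)$, $t=2^j$ and $\varrho=2\sqrt t\,(\log t)^{-\kappa}$. For large $j$ we have $\varrho\ge t^{0.47}$. The process $\sigma_t\mathsf B$ visits $B(0,2\varrho)$ after time $t/2$ with probability at most $C(\varrho/\sqrt t)^{d-2}$. By (4),
$$\mathbb P\Big(\min_{t/2\le n\le t}|X_n|\le\varrho\Big)\le2^{-0.04j}+C(j\log2)^{-\kappa(d-2)}.$$
The right side is summable in $j$. The Borel–Cantelli lemma gives the stated rate of escape, and in particular transience. ∎
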